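\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\legen}[2]{\genfrac{(}{)}{}{}{#1}{#2}}

\begin{document}
\title{Quintuples of sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h_1,\ldots,h_k$ be integers. Answering a question of Littlewood, Hooley showed that when $k=3$ there are infinitely many $n$ for which every $n+h_i$ is a sum of two squares. We prove this for $k=5$ whenever the $h_i$ are congruent modulo $8$. The corresponding statement for $k=6$ is false. We also show that the sums of two squares contain infinitely many five-term arithmetic progressions of common difference $d$ if and only if $4\mid d$. The proofs rest on an Approximation Theorem for the rational numbers $s$ such that $s^2+\mu$ is a sum of two squares in a real quadratic field.
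\end{abstract}

\maketitle

\section{Introduction}

\subsection{Terminological preliminaries}
Let $\cS$ be the set of sums of two integer squares. The nonzero sums of two rational squares form a group under multiplication, and an integer that is a sum of two rational squares lies in $\cS$. We use these facts without comment. Put
\[ \cS_{m,a} \coloneqq \{n\in\Z \mid mn+a\in\cS\}. \]
Thus $\cS_{4,1}$ is the set of sums of two triangular numbers, and $\cS_{8,1}$ is the set of sums of a triangular number and twice a square. Every odd element of $\cS$ is accounted for by one of $\cS_{8,1}$ and $\cS_{8,5}$.

A finite set $H\subset\Z$ \textbf{recurs} in $X\subset\Z$ if $n+H\subset X$ for infinitely many integers $n$. The \textbf{recurrence number} $k(X)$ is the supremum of those $k$ such that every $k$-element set recurs in $X$. We call $H$ \textbf{admissible} if for each prime $p$ there is $n\in\Z_p$ such that all elements of $n+H$ are nonzero sums of two squares in $\Z_p$.

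For a finite set $T$ of primes, $\Z[1/T]$ denotes the ring of rational numbers that are $p$-integral for all $p\notin T$. We write $v_p$ for the $p$-adic valuation.

\subsection{The tuples problem for sums of two squares}
A set that recurs in $\cS$ is admissible. The converse is an analogue of the prime $k$-tuples conjecture. It has been conjectured in quantitative form by Connors and Keating \cite{CK97} for pairs, and by Freiberg, Kurlberg and Rosenzweig \cite{FKR17} in general. Littlewood asked whether every three-element set recurs in $\cS$, and Hooley \cite{Ho73} proved that it does, using ternary quadratic forms. Triples were studied further by Cochrane and Dressler \cite{CD87} and by Kimmel and Kuperberg \cite{KK24}.

The results known to us on longer patterns are of a different kind. Particular sets can be handled by identities or Pell equations. The sieve finds sums of two squares among some, but not all, of the elements of a translate of a large set \cite{McG22}. Additive combinatorics finds all patterns if one is allowed to dilate as well as translate \cite{GT10}, \cite{Ma12}. Here the set $H$ is prescribed, and we want all of its translate to lie in $\cS$.

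\subsection{Some motivating examples}

\begin{example}[Hooley]
One of any four consecutive integers is $3$ modulo $4$. So Hooley's theorem says precisely that $k(\cS)=3$.
\end{example}

\noindent
This obstruction disappears if we confine ourselves to the class of $1$ modulo $4$. The next one comes from the prime $3$.

\begin{example}
\label{SIXEX}
Let $m\in\{4,8\}$. Among six consecutive terms of a progression of difference $m$ there are two multiples of $3$, and these differ by $3m$. One of them has $3$-adic valuation $1$, so does not lie in $\cS$. Hence $k(\cS_{m,a})\leq 5$ for all $a$.
\end{example}

\begin{example}
\label{PARABOLAEX}
Let $t\equiv\pm3\pmod{10}$. The integers
\[ \frac{t^2-39}{10},\quad \frac{t^2+1}{10},\quad \frac{t^2+41}{10},\quad \frac{t^2+81}{10},\quad \frac{t^2+121}{10} \]
form a progression of difference $4$, and the second, fourth and fifth visibly lie in $\cS$. So $\{0,4,8,12,16\}$ recurs in $\cS$ provided that $t^2-39$ and $t^2+41$ both lie in $\cS$ for infinitely many such $t$. We will show that they do.
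\end{example}

\subsection{Results on quintuples}
Our first result solves Littlewood's problem, in its sharp form, for each of the two odd classes modulo $8$ that meet $\cS$.

\begin{thm}
\label{MAINTHM}
Let $a\in\{1,5\}$. For all $h_1,\ldots,h_5\in\Z$ there are infinitely many integers $n$ such that
\[ 8(n+h_1)+a,\ \ldots,\ 8(n+h_5)+a \]
are all sums of two squares. Consequently
\[ k(\cS_{8,1})=k(\cS_{8,5})=5. \]
\end{thm}

\noindent
In particular, any five integers that are congruent modulo $8$ recur in $\cS$. Next we prove the qualitative tuples conjecture for all five-term progressions.

\begin{thm}
\label{APTHM}
For $d\in\Z^+$, the following are equivalent:
\begin{itemize}
\item[(i)] The set $\{0,d,2d,3d,4d\}$ recurs in $\cS$.
\item[(ii)] The set $\{0,d,2d,3d,4d\}$ is admissible.
\item[(iii)] We have $4\mid d$.
\end{itemize}
\end{thm}

\noindent
Taking $d=4$, we find that there are infinitely many runs of five consecutive integers each of which is a sum of two triangular numbers. By Example \ref{SIXEX} there is no run of six.

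Both theorems follow from a single statement about $\cS_{4,1}$. We say that integers $g_1<g_2<g_3$ form a \textbf{good triple} if at least two of them are congruent modulo $3$ and at least one of the following holds:
\begin{itemize}
\item[(G1)] $g_1\equiv g_2\pmod 2$;
\item[(G2)] some prime $q\equiv3\pmod4$ divides exactly one of $g_3-g_1$ and $g_3-g_2$.
\end{itemize}

\begin{thm}\mbox{ }
\label{TRITHM}
\begin{itemize}
\item[a)] Let $H$ be a set of five integers, and suppose that three of its four largest elements form a good triple. Then every residue class modulo a power of $2$ contains infinitely many $n$ with $n+H\subset\cS_{4,1}$.
\item[b)] The hypothesis of part a) holds for $H=\{h_1,\ldots,h_5\}$ for all $(h_1,\ldots,h_5)$ outside a subset of $\Z^5$ of density $0$.
\end{itemize}
\end{thm}

\noindent
We do not prove that every admissible quintuple recurs in $\cS$, nor that $k(\cS_{4,1})=5$. The obstacle to the latter is described in \S\ref{REMARKSSEC}.

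\subsection{The Approximation Theorem and the Parabola Theorem}
We follow the plan of Example \ref{PARABOLAEX}: three conditions are made to hold identically, and two quadratic polynomials remain. These are dealt with by the next result and its corollary.

\begin{thm}[Approximation Theorem]
\label{APPROXTHM}
Let $D\in\Z^+$ be a nonsquare, and put $L=\Q(\sqrt D)$. Let $T$ be a finite set of primes containing $2$, such that $-1$ is a square in $L\otimes\Q_p$ for all $p\in T$. Let $\mu=\mu_1+\mu_2\sqrt D$ with $\mu_1,\mu_2\in\Z[1/T]$ and $\mu_2\neq0$. Then
\[ \{s\in\Z[1/T] \mid s^2+\mu \text{ is a sum of two squares in } L\} \]
is dense in $\prod_{p\in T}\Q_p$.
\end{thm}

\begin{cor}
\label{PAIRCOR}
Let $B\in\Z^+$ be a product of primes congruent to $1$ modulo $4$. Let $c,c'$ be integers with $c\equiv c'\equiv1\pmod8$ and $c<0$. Then for every odd integer $t_0$ and every $k\in\Z^+$ there are infinitely many integers $t\equiv t_0\pmod{2^kB}$ such that $t^2+c$ and $t^2+c'$ both lie in $\cS$.
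\end{cor}

\begin{thm}[Parabola Theorem]
\label{PARABOLATHM}
Let $g_1<g_2<g_3$ be a good triple. Then there are an odd integer $F$ and a product $B\in\Z^+$ of primes congruent to $1$ modulo $4$ such that $F^2<8B$ and
\[ F^2+8B(g_2-g_1),\qquad F^2+8B(g_3-g_1) \]
are both squares.
\end{thm}

\noindent
The Approximation Theorem is proved by finding a suitable point on a split conic $xy=K$. This amounts to finding a divisor of $K$ in a prescribed residue class, which can be done if $K$ has enough prime factors of the right kind. That technique is used for isotropic binary forms in \cite[\S4.3]{CPRT23}, where almost every integer supplies the needed primes. In our situation $K$ is far from typical, and we force it to be divisible by high powers of chosen primes by moving along the solutions of a Pell equation. That the chosen primes generate enough residue classes is an argument of Gupta and Murty \cite{GM84}, in the form given by Heath-Brown \cite{HB86}.

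The Parabola Theorem combines the duplication formula on an elliptic curve with a theorem of Green and Tao \cite{GT10}. Quadratic substitutions and Pell equations are also the tools with which Grechuk and Agbanwa \cite{GA26} show that polynomials such as $x^6-4$ take infinitely many values in $\cS$.

The local computations are collected in \S2. We prove Theorem \ref{APPROXTHM} and Corollary \ref{PAIRCOR} in \S3, and Theorem \ref{PARABOLATHM} in \S4. The results on quintuples are deduced in \S5.

\section{The local case}

\subsection{A family of split conics}
Throughout this section $D$, $T$ and $\mu$ are as in Theorem \ref{APPROXTHM}. For a commutative ring $A$ we put $A[\theta]\coloneqq A[X]/(X^2-D)$, where $\theta$ is the class of $X$. Thus $L=\Q[\theta]$ and $L\otimes\Q_p=\Q_p[\theta]$. We write elements of $A[\theta]$ as $x=x_1+x_2\theta$, and we put
\[ \Nm(x)\coloneqq x_1^2-Dx_2^2,\qquad G(A)\coloneqq\{x\in A[\theta]\mid \Nm(x)=1\}. \]

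Let $E$ be $\Q$ or $\Q_p$. For $\kappa,w\in E^\times$ and $\eta\in G(E)$, define
\[ K(\kappa,\eta)\coloneqq\mu_2\eta_1-(\kappa^2+\mu_1)\eta_2,\qquad W\coloneqq w+\frac{K(\kappa,\eta)}{2w}\,\theta. \]
Since $\eta^{-1}=\eta_1-\eta_2\theta$, the coefficient of $\theta$ in $W^2+\kappa^2\eta-\mu\eta^{-1}$ is
\[ K(\kappa,\eta)+\kappa^2\eta_2-(\mu_2\eta_1-\mu_1\eta_2)=0. \]
So we may define $s=s(\kappa,\eta,w)\in E$ by
\begin{equation}
\label{SEQ}
2\kappa s=W^2+\kappa^2\eta-\mu\eta^{-1}.
\end{equation}
When $E=\Q_p$, this is a continuous function of $(\kappa,\eta,w)$.

\begin{lemma}
\label{IDLEMMA}
If $\eta=\xi^2$ with $\xi\in G(E)$, then $s^2+\mu=(s-\kappa\eta)^2+(\xi W)^2$.
\end{lemma}
\begin{proof}
The right hand side is $s^2+\eta(W^2+\kappa^2\eta-2\kappa s)$. Now apply (\ref{SEQ}).
\end{proof}

\noindent
Our task is therefore to choose the parameters over $\Q$ so that $s$ is close to a given value at each $p\in T$ and integral at every other prime.

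\subsection{Primes in $T$}

\begin{lemma}
\label{TLEMMA}
Let $p\in T$ and $s_p\in\Q_p$. For every $\kappa\in\Q_p$ of sufficiently large absolute value there is $w\in\Q_p^\times$ with $s(\kappa,1,w)=s_p$.
\end{lemma}
\begin{proof}
In $\Q_p[\theta]$, both $-1$ and all elements close to $1$ are squares. So for large $\kappa$ there is $W\in\Q_p[\theta]$ with
\[ W^2=-\kappa^2\left(1-\frac{2s_p}{\kappa}-\frac{\mu}{\kappa^2}\right)=2\kappa s_p-\kappa^2+\mu. \]
Comparing coefficients of $\theta$ gives $2W_1W_2=\mu_2=K(\kappa,1)$. Hence $W_1\neq0$, and $w=W_1$ does what is required.
\end{proof}

\subsection{Primes outside $T$}

\begin{lemma}
\label{INTLEMMA}
Let $p\notin T$, let $\xi\in G(\Z_p)$, put $\eta=\xi^2$, and let $\kappa,w\in\Q_p^\times$. Then $s(\kappa,\eta,w)\in\Z_p$ in each of the following cases:
\begin{itemize}
\item[a)] $\kappa\in\Z_p^\times$, $w\in\Z_p$ and $K(\kappa,\eta)\in w\Z_p$;
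\item[b)] $v_p(\kappa)=-1$, $\xi_1\in\Z_p^\times$ and $w-\iota\kappa\xi_1\in\Z_p$ for some $\iota\in\Z_p$ with $\iota^2=-1$.
\end{itemize}
\end{lemma}
\begin{proof}
Note that $p$ is odd and $\mu\in\Z_p[\theta]$.

a) We have $W\in\Z_p[\theta]$, so this is clear from (\ref{SEQ}).

b) Write $w=\iota\kappa\xi_1+y$ with $y\in\Z_p$. Then $v_p(w)=-1$. Since $\eta_2=2\xi_1\xi_2$, we have $K(\kappa,\eta)\in-2\kappa^2\xi_1\xi_2+\Z_p$, and thus
\[ K(\kappa,\eta)-2w\iota\kappa\xi_2\in-2y\iota\kappa\xi_2+\Z_p\subset p^{-1}\Z_p. \]
Dividing by $2w$ gives $W_2-\iota\kappa\xi_2\in\Z_p$. So $W=\iota\kappa\xi+Y$ with $Y\in\Z_p[\theta]$, and (\ref{SEQ}) becomes
\[ 2\kappa s=2\iota\kappa\xi Y+Y^2-\mu\eta^{-1}\in\kappa\Z_p[\theta]. \qedhere \]
\end{proof}

\subsection{Zeros of $K$}
To apply Lemma \ref{INTLEMMA}a) when $w$ is highly divisible by $p$, we need $K(\kappa,\eta)$ to be $p$-adically small. The next two lemmas will let us arrange this.

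\begin{lemma}
\label{LOGLEMMA}
Let $p$ be odd, and let $\lambda\in G(\Z_p)$ satisfy $\lambda\equiv1\pmod p$ and $\lambda\neq1$.
\begin{itemize}
\item[a)] The closure of the group generated by $\lambda$ is open in $G(\Q_p)$ and isomorphic to $\Z_p$.
\item[b)] We have $v_p((\lambda^n)_2)=v_p(\lambda_2)+v_p(n)$ for all $n\in\Z^+$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $y\mapsto\exp(y\theta)$ is an isomorphism of topological groups from $p\Z_p$ onto the open subgroup $\{x\in G(\Z_p)\mid x\equiv1 \pmod p\}$. The coefficient of $\theta$ in $\exp(y\theta)$ is $y+Dy^3/3!+\cdots$, which has the same valuation as $y$. Both parts follow.
\end{proof}

\begin{lemma}
\label{ZEROLEMMA}
Let $\eta^*\in G(\Q_p)$ with $\eta_2^*\neq0$, and suppose that $\mu_2\eta_1^*/\eta_2^*-\mu_1=r^2$ for some $r\in\Q_p^\times$. Let $U$ be an open subgroup of $G(\Q_p)$. Then for every $\kappa$ sufficiently close to $r$ there is $\eta\in\eta^*U$ with $K(\kappa,\eta)=0$.
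\end{lemma}
\begin{proof}
Put $b=\mu_2/\eta_2^*\neq0$. Then $r^2+\mu=b\eta^*$, so $\Nm(r^2+\mu)=b^2$. For $\kappa$ near $r$, the number $\Nm(\kappa^2+\mu)$ therefore has a square root $b(\kappa)\in\Q_p^\times$, with $b(\kappa)\to b$ as $\kappa\to r$. The element $\eta=(\kappa^2+\mu)/b(\kappa)$ lies in $G(\Q_p)$, satisfies $K(\kappa,\eta)=0$, and tends to $\eta^*$.
\end{proof}

\section{Proof of the Approximation Theorem}

\subsection{Generating $\F_\ell^\times$}
We use the following weak form of \cite[Lemma 1]{HB86}. It also follows directly from the linear sieve and the Bombieri-Vinogradov theorem.

\begin{thm}[Heath-Brown]
\label{HBTHM}
Let $u,v$ be coprime positive integers with $16\mid v$, $u\equiv5\pmod8$ and $\gcd(\frac{u-1}{4},v)=1$. For large $x$ there are $\gg x/\log^2x$ primes $\ell\leq x$ with $\ell\equiv u\pmod v$ such that every prime factor of $\frac{\ell-1}{4}$ exceeds $\ell^{1/5}$.
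\end{thm}

\noindent
The next deduction is the method of \cite{GM84}. We include it because we need this exact statement.

\begin{prop}
\label{GMPROP}
Let $u,v$ be as in Theorem \ref{HBTHM}. Let $\gamma_1,\ldots,\gamma_5$ be multiplicatively independent positive integers, and suppose that $\legen{\gamma_1}{\ell}=-1$ for all primes $\ell\equiv u\pmod v$. Then $\gamma_1,\ldots,\gamma_5$ generate $\F_\ell^\times$ for infinitely many primes $\ell\equiv u\pmod v$.
\end{prop}
\begin{proof}
Let $\ell\leq x$ be one of the primes of Theorem \ref{HBTHM}, with $\ell\nmid\gamma_1\cdots\gamma_5$. Suppose that the $\gamma_j$ generate a proper subgroup of $\F_\ell^\times$. This subgroup contains a nonsquare, so its index is odd, and hence exceeds $\ell^{1/5}$. Its order is thus less than $x^{4/5}$.

Put $Y=\lfloor x^{4/25}\rfloor$. Since $(Y+1)^5>x^{4/5}$, the pigeonhole principle gives a nonzero $(a_1,\ldots,a_5)\in\Z^5$ with all $|a_j|\leq Y$ such that $\ell$ divides the numerator of $\gamma_1^{a_1}\cdots\gamma_5^{a_5}-1$. There are $O(Y^5)$ such numerators. Each is nonzero and has $O(Y)$ prime factors. So the number of such $\ell$ is $O(x^{24/25})=o(x/\log^2x)$.
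\end{proof}

\subsection{Proof of Theorem \ref{APPROXTHM}}
For each $p\in T$, let $\Omega_p\subset\Q_p$ be a nonempty open set. By Lemma \ref{IDLEMMA}, it suffices to find $\kappa,w\in\Q^\times$ and $\xi\in G(\Z)$ such that $s(\kappa,\xi^2,w)$ lies in $\Omega_p$ for $p\in T$ and in $\Z_p$ for $p\notin T$. We will take
\[ \kappa=\frac{\kappa_0}{\ell},\qquad w=\frac{w_0d}{\ell}, \]
where $\kappa_0,w_0\in\Z[1/T]^\times$, $\ell$ is a prime and $d$ is composed of seven auxiliary primes. The order of the choices matters: first the auxiliary primes, then $\ell$, then $d$, and finally $\xi$.

\vskip 0.1in
\noindent Step 1: We reduce the conditions at $T$ to congruences. Put $P=\prod_{p\in T}p$. Fix an integer $\ell_0$ with $\ell_0\equiv5\pmod8$ and $\ell_0\equiv2\pmod p$ for all odd $p\in T$. By Lemma \ref{TLEMMA}, if $\kappa_0$ is the reciprocal of a large enough power of $P$, then for each $p\in T$ there is $w_p\in\Q_p^\times$ with $s(\kappa_0/\ell_0,1,w_p)\in\Omega_p$. Put
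\[ w_0=\prod_{p\in T}p^{v_p(w_p)},\qquad d_p=\frac{\ell_0w_p}{w_0}\in\Z_p^\times. \]
By the continuity of $s$ and the Chinese Remainder Theorem, there are a power $M$ of $P$ with $16\mid M$ and an integer $d_0$, congruent to $d_p$ modulo $M\Z_p$ for all $p\in T$, with the following property. If $\ell,d\in\Z$ and $\eta\in G(\Z)$ satisfy
\begin{equation}
\label{CONGEQ}
\ell\equiv\ell_0,\qquad d\equiv d_0,\qquad \eta\equiv1\pmod M,
\end{equation}
then $s(\kappa_0/\ell,\eta,w_0d/\ell)\in\Omega_p$ for all $p\in T$. Both $\ell_0$ and $d_0$ are coprime to $M$.

\vskip 0.1in
\noindent Step 2: We choose a unit. Fix a prime $q\notin T$ with $v_q(\mu_2)=0$. Because $D$ is a positive nonsquare, $G(\Z)$ contains an element $\varepsilon$ of infinite order. Passing to a power, we may assume that $\varepsilon\equiv1\pmod{Mq}$. Put $\eta^*=\varepsilon^2$. By Lemma \ref{LOGLEMMA}b), after replacing $\varepsilon$ by $\varepsilon^q$ if necessary, we may assume that $v_q(\eta_2^*)$ is odd. Put
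\[ R\coloneqq\frac{\mu_2\eta_1^*}{\eta_2^*}-\mu_1. \]
Then $v_q(R)=-v_q(\eta_2^*)$ is odd. In particular $R\neq0$ and $R\neq\kappa_0^2$.

\vskip 0.1in
\noindent Step 3: We choose the auxiliary primes. The conductor of the quadratic character attached to $\Q(\sqrt R)$ is divisible by $q$, and $q\nmid M$. So by Dirichlet's theorem, every reduced class modulo $M$ contains infinitely many primes $\rho$ with $\legen{R}{\rho}=1$. Choose distinct such primes $\rho_0,\ldots,\rho_6$ with
\[ \rho_0\equiv d_0\pmod M,\qquad \rho_1\equiv\cdots\equiv\rho_6\equiv-1\pmod M, \]
so large that $R$ and $R-\kappa_0^2$ are units at each of them. Put $\Pi=\rho_0\cdots\rho_6$.

For each $j$ choose $r_j\in\Z_{\rho_j}^\times$ with $r_j^2=R$. Since $\rho_1\equiv\rho_6\equiv3\pmod4$, we may choose the signs of $r_1$ and $r_6$ so that
\begin{equation}
\label{SIGNEQ}
\legen{\kappa_0/r_1}{\rho_1}=-1,\qquad \legen{\kappa_0/r_6}{\rho_6}=1.
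\end{equation}
Since $R-\kappa_0^2$ is a unit at $\rho_j$, we also have
\begin{equation}
\label{PMEQ}
\kappa_0/r_j\not\equiv\pm1\pmod{\rho_j}\qquad(0\leq j\leq6).
\end{equation}

Fix $N\in\Z^+$ with $\varepsilon^N\equiv1\pmod\Pi$, and let $U_j$ be the closure in $G(\Q_{\rho_j})$ of the group generated by $\varepsilon^{2N}$. By Lemma \ref{LOGLEMMA}a), $U_j$ is open and isomorphic to $\Z_{\rho_j}$. By Lemma \ref{ZEROLEMMA}, there is $e\in\Z^+$ such that if an integer $\ell$ satisfies
\begin{equation}
\label{ELLEQ}
\ell\equiv\kappa_0/r_j\pmod{\rho_j^e}\qquad(0\leq j\leq6),
\end{equation}
then for each $j$ the function $\eta\mapsto K(\kappa_0/\ell,\eta)$ has a zero in $\eta^*U_j$.

\vskip 0.1in
\noindent Step 4: We choose $\ell$. The congruences (\ref{ELLEQ}) and $\ell\equiv\ell_0\pmod M$ define a reduced class $u$ modulo $v=M\Pi^e$. We have $16\mid v$ and $u\equiv5\pmod8$. By (\ref{PMEQ}) and the choice of $\ell_0$, we also have $\gcd(\frac{u-1}{4},v)=1$.

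For $1\leq j\leq5$ put $\gamma_j=\rho_j\rho_6$. These integers are multiplicatively independent and congruent to $1$ modulo $M$. For any prime $\ell\equiv u\pmod v$, quadratic reciprocity and (\ref{SIGNEQ}) give
\[ \legen{\gamma_1}{\ell}=\legen{\ell}{\rho_1}\legen{\ell}{\rho_6}=-1. \]
So by Proposition \ref{GMPROP} there is a prime $\ell\equiv u\pmod v$, not dividing $D\varepsilon_1$, such that $\gamma_1,\ldots,\gamma_5$ generate $\F_\ell^\times$. Put $\kappa=\kappa_0/\ell$.

\vskip 0.1in
\noindent Step 5: We choose $d$. As $\ell\equiv1\pmod4$, there is $\iota\in\Z_\ell$ with $\iota^2=-1$. By Step 4 there are integers $a_1,\ldots,a_5\geq0$ such that $d=\rho_0\gamma_1^{a_1}\cdots\gamma_5^{a_5}$ satisfies
\begin{equation}
\label{DEQ}
w_0d\equiv\iota\kappa_0\varepsilon_1\pmod\ell.
\end{equation}
We have $d\equiv d_0\pmod M$. Put $w=w_0d/\ell$.

\vskip 0.1in
\noindent Step 6: We choose $\xi$. For $m\in\Z$, consider
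\[ \xi=\varepsilon^{1+N(\ell^2-1)m},\qquad \eta=\xi^2=\eta^*\cdot(\varepsilon^{2N})^{(\ell^2-1)m}. \]
The group $G(\F_\ell)$ has order $\ell-1$ or $\ell+1$, so $\xi\equiv\varepsilon\pmod\ell$ for every $m$.

The $\rho_j$ are distinct, and by (\ref{PMEQ}) and (\ref{ELLEQ}) none of them divides $\ell^2-1$. Hence $(\ell^2-1)\Z$ is dense in $\prod_j\Z_{\rho_j}$, and so as $m$ varies the elements $\eta$ are dense in $\prod_j\eta^*U_j$. By Step 3, the function $K(\kappa,\cdot)$ has a zero in each factor. We may therefore fix $m$ such that
\begin{equation}
\label{KEQ}
K(\kappa,\eta)\in d\,\Z_{\rho_j}\qquad(0\leq j\leq6).
\end{equation}

\vskip 0.1in
\noindent Step 7: We check $s=s(\kappa,\eta,w)$ at every prime $p$.
\begin{itemize}
\item If $p\in T$, then $s\in\Omega_p$, because (\ref{CONGEQ}) holds.
\item If $p=\ell$, then $\xi_1\equiv\varepsilon_1\not\equiv0\pmod\ell$, and (\ref{DEQ}) shows that $w-\iota\kappa\xi_1\in\Z_\ell$. So $s\in\Z_\ell$ by Lemma \ref{INTLEMMA}b).
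\item If $p\mid\Pi$, then $\kappa\in\Z_p^\times$ and $w\Z_p=d\Z_p$. So $s\in\Z_p$ by (\ref{KEQ}) and Lemma \ref{INTLEMMA}a).
\item At every other prime both $\kappa$ and $w$ are units, and Lemma \ref{INTLEMMA}a) applies again. \qed
\end{itemize}

\subsection{Proof of Corollary \ref{PAIRCOR}}
Put $D=-c$. This is positive, and it is not a square because $D\equiv7\pmod8$. Let $T$ be the set of primes dividing $2B$. For odd $p\in T$, the number $-1$ is a square in $\Q_p$. It is a square in $\Q_2[\theta]$ because $-1=\theta^2/c$ and $c$ is a square in $\Q_2$. Put
\[ u=\frac2B,\qquad t(s)=\frac{s^2+u^2-c'}{2u},\qquad \mu=u^2-c'-2u\theta. \]
Then $D$, $T$ and $\mu$ satisfy the hypotheses of Theorem \ref{APPROXTHM}. For $t=t(s)$ we have
\begin{equation}
\label{PAIREQ}
t^2+c'=s^2+(t-u)^2,\qquad s^2+\mu=2u(t-\theta),\qquad \Nm(s^2+\mu)=4u^2(t^2+c).
\end{equation}

We claim that for each $p\in T$ there is $s_p\in\Q_p$ with $t(s_p)=t_0$. Equivalently, $2ut_0-u^2+c'$ is a square in $\Q_p$. If $p\mid B$, then $v_p(u)<0$, so this number lies in $-u^2(1+p\Z_p)$ and is a square. If $p=2$, it equals $4(Bt_0-1)/B^2+c'$, which is $1$ modulo $8$. This proves the claim.

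Thus the open sets $\Omega_p=\{s\in\Q_p\mid t(s)\in t_0+2^kB\Z_p\}$ are nonempty. By Theorem \ref{APPROXTHM}, there are infinitely many $s\in\Z[1/T]$ that lie in all of them and satisfy $s^2+\mu=x^2+y^2$ for some $x,y\in L$. For such $s$, the number $t=t(s)$ is an integer congruent to $t_0$ modulo $2^kB$. Moreover
\[ \Nm(s^2+\mu)=\Nm_{\Q(i)/\Q}\bigl(\Nm_{L(i)/\Q(i)}(x+iy)\bigr) \]
is a sum of two rational squares. So (\ref{PAIREQ}) shows that $t^2+c$ and $t^2+c'$ lie in $\cS$. Each $t$ arises from at most two values of $s$, and the result follows. \qed

\section{Proof of the Parabola Theorem}

\noindent
We need the following case of \cite[Cor. 1.7 and Cor. 1.9]{GT10}. It concerns systems of complexity at most $2$, for which the results of that paper are unconditional.

\begin{thm}[Green-Tao]
\label{GTTHM}
Let $\psi_1,\ldots,\psi_4\colon\Z^2\to\Z$ be affine-linear forms whose linear parts are pairwise linearly independent. Suppose that no prime divides all values of $\psi_1\psi_2\psi_3\psi_4$. Let $C\subset\R^2$ be a nonempty open convex cone on which the four linear parts are positive. Then there are infinitely many points of $C\cap\Z^2$ at which all the $\psi_i$ are prime.
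\end{thm}

\noindent
Let $g_1<g_2<g_3$ be a good triple. Put $\alpha=g_2-g_1$ and $\beta=g_3-g_1$, so $0<\alpha<\beta$.

\vskip 0.1in
\noindent Step 1: For variables $a,b$, put
\[ \lambda_1=a,\qquad\lambda_2=a+2\alpha b,\qquad\lambda_3=a+2\beta b, \]
\[ B_0=b\lambda_1\lambda_2\lambda_3,\qquad F_0=a^2-4\alpha\beta b^2=\lambda_1\lambda_2+\lambda_1\lambda_3-\lambda_2\lambda_3. \]
Factoring a difference of two squares, one checks that
\begin{equation}
\label{DUPEQ}
\begin{aligned}
F_0^2+8\alpha B_0&=(a^2+4\alpha ab+4\alpha\beta b^2)^2,\\
F_0^2+8\beta B_0&=(a^2+4\beta ab+4\alpha\beta b^2)^2.
\end{aligned}
\end{equation}
These are the classical duplication formulas for $y^2=x(x+2\alpha)(x+2\beta)$, at $x=a/b$.

\vskip 0.1in
\noindent Step 2: We define a sign $\sigma$, positive integers $q_1,q_2,q_3,m$ and an integer $a_0$ such that, whenever $a\equiv a_0$ and $b\equiv1\pmod m$, the four numbers
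\begin{equation}
\label{FORMSEQ}
b,\qquad \frac{\sigma\lambda_1}{q_1},\qquad\frac{\sigma\lambda_2}{q_2},\qquad\frac{\lambda_3}{q_3}
\end{equation}
are integers that are congruent to $1$ modulo $4$ and coprime to $m$. Observe that for odd $a$ and $b$ we have $\lambda_2\equiv(-1)^\alpha a$ and $\lambda_3\equiv(-1)^\beta a\pmod4$.

Suppose first that $\alpha$ is even. Then we take $q_1=q_2=q_3=1$, $m=4$ and $a_0=\sigma=(-1)^\beta$.

Now suppose that $\alpha$ is odd. By (G2), there is a prime $q\equiv3\pmod4$ that divides $g_3-g_j$ for exactly one $j\in\{1,2\}$. Put
\[ q_j=q_3=q,\qquad q_{3-j}=1,\qquad m=4q^2. \]
Choose $\sigma\in\{\pm1\}$ with $(-1)^\beta\sigma q_1\equiv-1\pmod4$, and require that $a_0\equiv\sigma q_1\pmod4$. Since $q_2\equiv-q_1$ and $q_3\equiv-1\pmod4$, we get
\[ \lambda_1\equiv\sigma q_1,\qquad\lambda_2\equiv\sigma q_2,\qquad\lambda_3\equiv q_3\pmod4. \]
Require also that $a_0\equiv-2\beta\pmod q$. Then $q$ divides $\lambda_j$ and $\lambda_3$ but not $\lambda_{3-j}$. At most two of the $q\geq3$ lifts of this class modulo $q^2$ make $\lambda_j$ or $\lambda_3$ divisible by $q^2$, and we take $a_0$ in one of the others. These choices have the stated properties.

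\vskip 0.1in
\noindent Step 3: Consider the ray $a=2\sigma\sqrt{\alpha\beta}\,b$, $b>0$, in $\R^2$. Because $\alpha<\sqrt{\alpha\beta}<\beta$, the four forms (\ref{FORMSEQ}) are positive on it. Hence $B_0>0$ there, while $F_0=0$. Since $F_0^2$ and $B_0$ are both homogeneous of degree $4$, there is an open convex cone $C$ containing this ray on which the forms (\ref{FORMSEQ}) are positive and $F_0^2<8B_0$.

Substitute $a=a_0+mX$ and $b=1+mY$ in (\ref{FORMSEQ}). We get four affine-linear forms $\Z^2\to\Z$ with pairwise linearly independent linear parts. By Step 2, their values are coprime to $m$. For a prime $p\nmid m$, we can arrange that $b\equiv1$ and $a\not\equiv0,-2\alpha,-2\beta\pmod p$. This is clear for $p\geq5$, and for $p=3$ it holds because two of the $g_i$ are congruent modulo $3$. So no prime divides all values of the product.

We apply Theorem \ref{GTTHM} to a narrower cone about the same ray, so that $(a,b)\in C$ for all large $(X,Y)$ in that cone. This gives $(a,b)\in C$, with $a\equiv a_0$ and $b\equiv1\pmod m$, for which the numbers (\ref{FORMSEQ}) are all prime. By Step 2 these primes are congruent to $1$ modulo $4$.

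\vskip 0.1in
\noindent Step 4: In both cases of Step 2 we have $q_1q_2q_3=q_3^2$, and $q_3$ divides at least two of the $\lambda_i$, hence divides $F_0$. Put $B=B_0/q_3^2$ and $F=F_0/q_3$. Then $B$ is the product of the four primes of Step 3, the integer $F$ is odd, and $F^2<8B$. By (\ref{DUPEQ}), the integers $F^2+8\alpha B$ and $F^2+8\beta B$ are rational squares, hence squares. \qed

\section{Proofs of the remaining theorems}

\subsection{Proof of Theorem \ref{TRITHM}a)}
Write $H=\{g_0,g_1,g_2,g_3,g_4\}$, where $g_0$ is the least element and $g_1<g_2<g_3$ is a good triple. Let $B$ and $F$ be as in Theorem \ref{PARABOLATHM}, and put
\[ c_i=F^2+8B(g_i-g_1)\qquad(0\leq i\leq4). \]
Each $c_i$ is congruent to $1$ modulo $8$. The numbers $c_1,c_2,c_3$ are squares, and $c_0\leq F^2-8B<0$.

Let a class $n_0$ modulo $2^k$ be given. Since $B\equiv1\pmod4$, the integer $2B(4(n_0+g_1)+1)-F^2$ is congruent to $1$ modulo $8$. Also $-1$ is a square modulo $B$. So there is an odd integer $t_0$ with
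\begin{equation}
\label{TZEROEQ}
t_0^2+F^2\equiv2B\bigl(4(n_0+g_1)+1\bigr)\pmod{2^{k+3}B}.
\end{equation}
By Corollary \ref{PAIRCOR} with $c=c_0$ and $c'=c_4$, there are infinitely many $t\equiv t_0\pmod{2^{k+3}B}$ such that $t^2+c_0$ and $t^2+c_4$ lie in $\cS$. For such $t$, all five numbers $t^2+c_i$ lie in $\cS$. By (\ref{TZEROEQ}), there is an integer $n\equiv n_0\pmod{2^k}$ with $t^2+F^2=2B(4(n+g_1)+1)$. Then
\[ 4(n+g_i)+1=\frac{t^2+c_i}{2B}\qquad(0\leq i\leq4). \]
As $2B\in\cS$, each of these integers is a sum of two rational squares, so lies in $\cS$. Each $n$ comes from at most two values of $t$, so we obtain infinitely many $n$. \qed

\subsection{Proof of Theorem \ref{TRITHM}b)}
We may discard the tuples with a repeated coordinate. Two of the four largest coordinates are congruent modulo $3$; choose three of the four that include such a pair. If this triple is not good, then (G2) fails. So there are distinct indices $i,j,k$ such that no prime $q\equiv3\pmod4$ divides exactly one of $h_k-h_i$ and $h_k-h_j$. For fixed $i,j,k$ and any $Q$, the Chinese Remainder Theorem bounds the upper density of such tuples by
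\[ \prod_{\substack{q\leq Q\\ q\equiv3\ (\mathrm{mod}\ 4)}}\left(1-\frac{2(q-1)}{q^2}\right). \]
This tends to $0$ as $Q\to\infty$, and there are finitely many choices of $i,j,k$. \qed

\subsection{Proof of Theorem \ref{MAINTHM}}
By adjoining further integers if necessary, we may assume that the $h_i$ are distinct. Put $H=\{2h_1,\ldots,2h_5\}$. Two of the four largest elements of $H$ are congruent modulo $3$. Together with either of the other two they form a triple satisfying (G1), which is therefore good. By Theorem \ref{TRITHM}a), there are infinitely many integers $n'=2n+\frac{a-1}{4}$ such that
\[ 4(n'+2h_i)+1=8(n+h_i)+a \]
lies in $\cS$ for all $i$. So $k(\cS_{8,a})\geq5$, and Example \ref{SIXEX} gives equality. \qed

\subsection{Proof of Theorem \ref{APTHM}}
That (i) implies (ii) is clear.

Suppose that $4\nmid d$, and that $n\in\Z_2$ is such that $n,n+d,\ldots,n+4d$ are all sums of two squares in $\Z_2$. If $d$ is odd, one of these is $3$ modulo $4$, which is impossible. The same happens if $d\equiv2\pmod4$ and $n$ is odd. If $d\equiv2\pmod4$ and $n$ is even, then halving all five numbers returns us to the case of odd $d$. So (ii) implies (iii).

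Finally, let $d=4e$ and $H=\{0,e,2e,3e,4e\}$. We have $e\equiv4e\pmod3$ and $e\equiv3e\pmod2$, so $e<3e<4e$ is a good triple. By Theorem \ref{TRITHM}a), the set $H$ recurs in $\cS_{4,1}$, and hence $4H$ recurs in $\cS$. So (iii) implies (i). \qed

\subsection{Remarks on the hypothesis of goodness}
\label{REMARKSSEC}
The tuples conjecture predicts that Theorem \ref{TRITHM}a) holds for every five-element set. Our argument cannot give this, because the conclusion of Theorem \ref{PARABOLATHM} is false for some triples. If $g_1,g_2,g_3$ are distinct modulo $3$, then one of the three numbers $F^2+8B(g_i-g_1)$ is $2$ modulo $3$.

There is also an obstruction of reciprocity type. Take the triple $0<9<10$, and suppose that $B$ is a product of primes congruent to $1$ modulo $4$ and that $F_1,F_2,F_3$ are odd positive integers with
\[ F_3^2-F_2^2=8B,\qquad F_3^2-F_1^2=80B. \]
The odd parts of $F_3\pm F_2$ and $F_3\pm F_1$ divide $5B$, so they are $1$ modulo $4$. The numbers $F_3\pm F_2$ have $2$-adic valuations $1$ and $2$ in some order, and adding them gives $2F_3\equiv6\pmod8$. The numbers $F_3\pm F_1$ have valuations $1$ and $3$ in some order, and adding them gives $2F_3\equiv2\pmod8$. This is a contradiction.

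The least element of $H$ is kept out of the triple in order to make $c_0$ negative. This makes $L$ a real quadratic field, and so provides the unit $\varepsilon$ of \S3.2. We do not know whether Corollary \ref{PAIRCOR} holds when $c$ and $c'$ are both positive.

\begin{thebibliography}{CPRT23}

\bibitem[CD87]{CD87} T. Cochrane and R.E. Dressler, \emph{Consecutive triples of sums of two squares.} Arch. Math. (Basel) 49 (1987), 301--304.

\bibitem[CK97]{CK97} R.D. Connors and J.P. Keating, \emph{Two-point spectral correlations for the square billiard.} J. Phys. A 30 (1997), 1817--1830.

\bibitem[CPRT23]{CPRT23} P.L. Clark, P. Pollack, J. Rouse and K. Thompson, \emph{Densities of integer sets represented by quadratic forms.} arXiv preprint, 2023.

\bibitem[FKR17]{FKR17} T. Freiberg, P. Kurlberg and L. Rosenzweig, \emph{Poisson distribution for gaps between sums of two squares and level spacings for toral point scatterers.} Commun. Number Theory Phys. 11 (2017), 837--877.

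\bibitem[GA26]{GA26} B. Grechuk and J. Agbanwa, \emph{On the polynomial values represented by binary quadratic forms.} arXiv:2607.06627, 2026.

\bibitem[GM84]{GM84} R. Gupta and M.R. Murty, \emph{A remark on Artin's conjecture.} Invent. Math. 78 (1984), 127--130.

\bibitem[GT10]{GT10} B. Green and T. Tao, \emph{Linear equations in primes.} Ann. of Math. (2) 171 (2010), 1753--1850.

\bibitem[HB86]{HB86} D.R. Heath-Brown, \emph{Artin's conjecture for primitive roots.} Quart. J. Math. Oxford Ser. (2) 37 (1986), 27--38.

\bibitem[Ho73]{Ho73} C. Hooley, \emph{On the intervals between numbers that are sums of two squares. II.} J. Number Theory 5 (1973), 215--217.

\bibitem[KK24]{KK24} N. Kimmel and V. Kuperberg, \emph{Consecutive runs of sums of two squares.} J. Number Theory 264 (2024), 135--147.

\bibitem[Ma12]{Ma12} L. Matthiesen, \emph{Linear correlations amongst numbers represented by positive definite binary quadratic forms.} Acta Arith. 154 (2012), 235--306.

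\bibitem[McG22]{McG22} O. McGrath, \emph{A variation of the prime $k$-tuples conjecture with applications to quantum limits.} Math. Ann. 384 (2022), 1343--1407.

\end{thebibliography}
\end{document}
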